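\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\relint}{relint}

\title{Generic point sets without large triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{MinMax Triangulation Problem} (Edelsbrunner, Preparata and West,
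1990) asks for the largest number $t_d(n)$ such that every set of $n$~points
in general position in~$\R^d$ has a triangulation with at least
$t_d(n)$~simplices. Brass showed that $t_3(n)=O(n^{5/3})$, and gave bounds
with exponent about~$d/2$ in higher dimensions.

We prove that the true exponent is~$1$ in every dimension:
$t_3(n)=O(n\log^3n)$, and $t_d(n)\le n\,2^{O(\sqrt{\log n})}$ for each
fixed~$d$. Whether $t_d(n)/n$ is bounded remains open.

As a consequence, there are $n$~facet normals in general position in~$\R^4$
for which every polytope has only $O(n\log^3n)$ vertices, although with free
normals a single monotone path can have $n(n-3)/2$ of them.
\end{abstract}

\maketitle

\section{Introduction}

In their study of tetrahedral meshes, Edelsbrunner, Preparata and
West~\cite{EPW} in 1990 raised the \emph{MinMax Triangulation Problem}: how
large a triangulation does \emph{every} point set in general position admit?
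Here $X\subset\R^d$ is in \emph{general position} if no hyperplane contains
$d+1$ of its points. A \emph{triangulation} of~$X$ is a geometric simplicial
complex with vertex set~$X$ and union~$\conv X$, and its \emph{size}~$|\cT|$
is its number of $d$-simplices. The problem, originally stated for $d=3$, is
to determine
\[
   t_d(n)\ :=\ \min_X\ \max_{\cT}\ |\cT|,
\]
where $X$ ranges over the $n$-point sets in general position in~$\R^d$
and~$\cT$ over the triangulations of~$X$. See also~\cite{BMP}.

No triangulation has fewer than $n-d$ simplices. The Upper Bound Theorem
allows no more than $O(n^{\lceil d/2\rceil})$, and points on the moment curve
attain this order~\cite{RS}. Thus for fixed $d\ge3$,
\begin{equation}\label{eq:trivial}
   n-d\ \le\ t_d(n)\ \le\ O\big(n^{\lceil d/2\rceil}\big).
\end{equation}

The difficulty lies in general position. A volume count shows that all
triangulations of a cubical grid have linear size, but perturbing the grid
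makes room for many flat simplices. Brass~\cite{Brass} estimated their number
and obtained
\[
   t_3(n)=O\big(n^{5/3}\big)
   \qquad\text{and}\qquad
   t_d(n)=O\Big(n^{\frac1d+\frac{d-1}{d}\lceil d/2\rceil}\Big).
\]
In the other direction, Aichholzer, Fabila-Monroy, Hackl, Huemer and
Urrutia~\cite{AFHHU} proved $t_d(n)\ge dn+\Omega(\log n)$. To our knowledge
these are the best bounds so far. They leave a polynomial gap whose exponent
grows with~$d$.

We close the gap in the exponent, in all dimensions, in favor of the left-hand
side of~\eqref{eq:trivial}.

\begin{maintheorem}
For each fixed $d\ge3$ and every $n>d$, there is a set of $n$~points in
general position in~$\R^d$ all of whose triangulations have size at most
$n\,2^{O(\sqrt{\log n})}$. For $d=3$ there is such a set all of whose
triangulations have size $O(n\log^3n)$. Therefore,
\[
   t_d(n)\ =\ n^{1+o(1)}\qquad\text{for every fixed } d\ge3.
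\]
\end{maintheorem}

This determines the exponent, but not the exact order of growth. In
particular, we do not decide whether $t_d(n)$ is linear or slightly
superlinear.

Our method resembles Pfeifle's solution~\cite{Pfeifle} of the Monotone Upper
Bound Problem in dimension~$4$, which rests on Barnette's facet
splitting~\cite{Barnette}. Pfeifle turns a hyperplane about the successive
members of a flag, each time by an angle too small to undo the earlier turns,
until it separates even from odd classes of vertices. A pencil of hyperplanes
then meets the vertices in an order fixed in advance. He uses this control to
make the number of vertices as large as possible, and we use a similar control to keep the
number small. In general dimension we split all facets at once, repeatedly and
on ever smaller scales. In dimension~$3$ we move points along a flag,
separating residue classes, and examine the gaps met by a pencil of planes. No
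theorem of~\cite{Pfeifle} is needed.

Several ingredients come from elsewhere. The distinction between simplices
that survive and simplices that collapse when a perturbation is undone is
Brass's~\cite{Brass}. Projections of high-dimensional grids were used by
Erd\H{o}s, F\"uredi, Pach and Ruzsa~\cite{EFPR}, and our count of barycenters
imitates the count of midpoints in~\cite{BCMW}. Our three-dimensional sets are
variants of those that Horton~\cite{Horton} and Valtr~\cite{Valtr} introduced
to avoid large empty convex polytopes. We cut them by planes as in the Cayley
trick~\cite{HRS}.

\smallskip
Section~\ref{sec:results} states the two bounds precisely and draws a
consequence for $4$-polytopes. In Section~\ref{sec:splitting} we build a
degenerate configuration in~$\R^d$ by repeated splitting, and in
Section~\ref{sec:barycenters} we bound the triangulations of its
perturbations. Section~\ref{sec:three} treats dimension~$3$ in three steps. We
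first exclude certain pairs of tetrahedra between two parallel planes
(Section~\ref{subsec:step1}), then count the tetrahedra that can coexist there
(Section~\ref{subsec:step2}), and finally choose the third coordinate so that
every tetrahedron lies between two such planes (Section~\ref{subsec:step3}).

\section{Main results}\label{sec:results}

\begin{theorem}\label{thm:general}
Let $d\ge3$, $q\ge2$ and $L\ge d$. There is a set $X^d_{q,L}$ of $q^L$~points
in general position in~$\R^d$ such that every triangulation of~$X^d_{q,L}$ has
size at most
\[
   (d+1)^L\,q^{L+d^2}.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:general} implies the first bound of the Main Theorem.
Given~$n$, put $q=\big\lceil2^{\sqrt{\log_2n}}\big\rceil$, and let $L$ be the
least integer with $L\ge d$ and $q^L\ge n$. Then $L\le d+\sqrt{\log_2n}$ and
$q^L\le nq^d$, so the bound is at most
\[
   n\,(d+1)^L\,q^{d^2+d}\ =\ n\,2^{O(\sqrt{\log n})}.
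\]
It also holds for every $n$-point subset of~$X^d_{q,L}$, because a
triangulation of a subset can be extended one point at a time without
decreasing its size. A new point inside the current convex hull subdivides the
simplex containing it, and a new point outside is joined to the boundary
simplices that it sees.~$\qed$
\end{remark}

In dimension~$3$ we can bound more than triangulations. A \emph{packing} on a
set $Z\subset\R^3$ is a family of tetrahedra with vertices in~$Z$ and pairwise
disjoint interiors.

\begin{theorem}\label{thm:three}
Let $n\ge4$, $K=\lceil\log_2n\rceil$ and $J=\lceil\log_3n\rceil$. There is a
set $Z_n$ of $n$~points in general position in~$\R^3$ such that every packing
on~$Z_n$ has at most
\[
   24\,nJK(K+1)+4\,nJ
\]
members.
\end{theorem}

This gives the second bound of the Main Theorem. The following polar form
should be compared with the $4$-polytopes of~\cite{Pfeifle}, which have
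$n$~facets and a monotone path through $n(n-3)/2$ vertices.

\begin{corollary}
For each $n\ge5$ there are vectors $a_1,\dots,a_n$ that positively
span~$\R^4$, any four of them linearly independent, such that for every
$b\in\R^n$ the polytope $\{u\in\R^4: a_i^Tu\le b_i\text{ for all }i\}$ has
$O(n\log^3n)$ vertices.
\end{corollary}

\begin{proof}
Take the vectors $(p,1)$ for $p\in Z_{n-1}$, together with $a_n=-(c,1)$. Here
$c$ is an interior point of $\conv Z_{n-1}$ that lies on no plane spanned
by~$Z_{n-1}$. The vertices with $a_n^Tu=b_n$ belong to a polytope of dimension
at most~$3$ with fewer than $n$~facets, so there are at most $2n$ of them. The
normal cone of any other vertex contains the cone over a tetrahedron with
vertices in~$Z_{n-1}$. Distinct normal cones have disjoint interiors, so these
tetrahedra form a packing.
\end{proof}

\section{Constructing the configurations $X^d_{q,L}$}\label{sec:splitting}

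\subsection{Splitting all points at once}

Regard a point $p\in\R^d$ as the normal $(p,1)$ of a facet of a polyhedron
in~$\R^{d+1}$. Replacing~$p$ by $q$~nearby collinear points then corresponds
to splitting that facet, by turning its hyperplane slightly about a flat of
codimension~$2$. We apply this operation $L$~times to all points.

\begin{definition}
Let $\gamma(j)=(1,j,\dots,j^{d-1})\in\R^d$ and $\e>0$. Put $Y_0=\{0\}$ and
\[
   Y_j\ :=\ Y_{j-1}+\{0,1,\dots,q-1\}\,\e^j\gamma(j)
   \qquad\text{for } j=1,\dots,L.
\]
Thus $Y:=Y_L$ is the image of the grid $G=\{0,1,\dots,q-1\}^L$ under the
linear map
\[
   \pi:\R^L\to\R^d,\qquad \pi(u)=\sum_{j=1}^L u_j\,\e^j\gamma(j).
\]
\end{definition}

The next lemma says that the orientation of a simplex is decided by the
earliest splittings that give it full dimension. Later splittings are too
small to interfere.

\begin{lemma}\label{lem:flag}
If $\e>0$ is sufficiently small, then $\pi$ maps any $d+1$ affinely
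independent points of~$G$ to affinely independent points of~$\R^d$.
\end{lemma}

\begin{proof}
Let $U$ be the $L\times d$ matrix whose columns are the differences between
$d$ of the points and the remaining one. It has rank~$d$. By the Cauchy--Binet
formula,
\[
   \det(\pi U)\ =\ \sum_{I} V_I\,\det(U_I)\ \e^{\sum_{j\in I}j}.
\]
Here $I$ ranges over the $d$-subsets of $\{1,\dots,L\}$, the matrix $U_I$
consists of the rows indexed by~$I$, and $V_I\ne0$ is a Vandermonde
determinant.

For $1\le r\le d$, let $i_r$ be the least index such that the first $i_r$ rows
of~$U$ have rank~$r$, and put $I^*=\{i_1,\dots,i_d\}$. Then
$\det U_{I^*}\ne0$. Any $I=\{j_1<\dots<j_d\}$ with $\det U_I\ne0$ has
$j_r\ge i_r$ for all~$r$. Hence $I^*$ alone contributes to the term of lowest
degree in~$\e$, and $\det(\pi U)\ne0$ for small $\e>0$. There are only
finitely many matrices~$U$ to consider.
\end{proof}

\subsection{Combinatorics of the configuration $Y$}

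From now on we fix $\e$ as in Lemma~\ref{lem:flag}.

\begin{proposition}\label{prop:Y}\
\begin{enumerate}
\item[(a)] $Y$ consists of $q^L$ points and affinely spans~$\R^d$.
\item[(b)] Every hyperplane contains at most $q^{d-1}$ points of~$Y$.
\item[(c)] The $(d+1)$-element subsets of~$Y$ have at most $(d+1)^Lq^L$
  distinct barycenters.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Since $L\ge d$, any two points of~$G$ belong to an affinely independent
subset of~$G$ of size $d+1$. Now apply Lemma~\ref{lem:flag}.

(b) By Lemma~\ref{lem:flag}, the points of~$G$ that are mapped into a given
hyperplane span a flat of some dimension $k\le d-1$. Such a flat projects
injectively to some $k$~coordinates, so it contains at most $q^k$ points
of~$G$.

(c) A sum of $d+1$ points of~$G$ is an integer vector with entries between~$0$
and $(d+1)(q-1)$. This sum determines the barycenter of their images.
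\end{proof}

\section{A count of barycenters that bounds all triangulations}
\label{sec:barycenters}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We show that every sufficiently small perturbation of~$Y$ into general
position may serve as~$X^d_{q,L}$. Suppose not. Then there are sets
$X^{(1)},X^{(2)},\dots$ in general position, labeled by~$G$ and converging
to~$Y$, each with a triangulation that exceeds the bound. After passing to a
subsequence, all these triangulations have the same set~$\cT$ of labeled
$d$-simplices.

For $\sigma\in\cT$, let $\sigma^{(\nu)}$ be the corresponding simplex
on~$X^{(\nu)}$, and let $\bar\sigma$ be the convex hull of the corresponding
points of~$Y$. Call $\sigma$ \emph{solid} if $\dim\bar\sigma=d$, and
\emph{flat} otherwise. We make two claims.

\smallskip
\noindent(1) \emph{If $\tau$ is solid and $\sigma\ne\tau$, then $\bar\sigma$
misses the interior of~$\bar\tau$.} Otherwise some convex combination of the
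vertices of~$\bar\sigma$ is interior to~$\bar\tau$. For large~$\nu$, the same
combination of the vertices of~$\sigma^{(\nu)}$ is interior to~$\tau^{(\nu)}$.
This cannot happen in a triangulation.

\smallskip
\noindent(2) \emph{The sets $\bar\tau$ with $\tau$ solid cover $\conv Y$.} An
interior point of $\conv Y$ lies in $\conv X^{(\nu)}$ for all large~$\nu$.
Hence for some $\sigma\in\cT$ it lies in $\sigma^{(\nu)}$ infinitely often,
and therefore in~$\bar\sigma$. The flat~$\bar\sigma$ have measure zero and the
union of the solid ones is closed, so the claim follows.

\smallskip
Let $S$ be the number of solid simplices. By~(1), their limits have distinct
barycenters. So $S\le(d+1)^Lq^L$ by Proposition~\ref{prop:Y}(c).

Now let $\sigma$ be flat. By (1) and~(2), the convex set $\bar\sigma$ is
covered by the facets of the solid simplices~$\bar\tau$. These facets span at
most $(d+1)S$ hyperplanes. A convex set that is covered by finitely many
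hyperplanes lies in one of them. By Proposition~\ref{prop:Y}(b), the number of
flat simplices is therefore at most
\[
   (d+1)\,S\,\binom{q^{d-1}}{d+1}\ \le\ S\,q^{d^2-1}.
\]
Altogether $|\cT|\le S\,(1+q^{d^2-1})\le(d+1)^Lq^{L+d^2}$, a contradiction.
\end{proof}

\section{Packing tetrahedra in dimension three}\label{sec:three}

This section proves Theorem~\ref{thm:three}.

\subsection{Outline of the construction}

We start with the points $0,1,\dots,n-1$ on a line and move them along the
flag $\R\subset\R^2\subset\R^3$. In the second coordinate we separate the odd
points from the even ones, and then repeat this within both classes by ever
smaller amounts. In the third coordinate we do the same with residues modulo
powers of~$3$, on a still more rapidly decreasing sequence of scales.

Now sweep $Z_n$ by the pencil of horizontal planes. The four vertices of a
tetrahedron are separated by one gap that is much wider than all other gaps
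between them. After rescaling, they lie almost in two parallel planes. Tetrahedra with
three vertices in one plane are easy to count. The work lies in those with two
vertices in each plane, of which there may be quadratically many for other
point sets.

\subsection{Properties of the planar set}

Let $\eta=1/(20n)$. For $0\le i<n$, let $b_0(i),\dots,b_{K-1}(i)$ be the
binary digits of~$i$, least significant first, and put
\[
   p_i\ :=\ \Big(\,i,\ \ \sum_{k=0}^{K-1}b_k(i)\,\eta^k+\delta_i\Big)\in\R^2,
   \qquad 0\le\delta_i<\eta^K.
\]
We choose the $\delta_i$ so that no two distinct segments spanned by these
points are parallel. This excludes only finitely many hyperplanes in the space
of the~$\delta_i$. In particular, no three points are collinear. We write $x$
and~$y$ for the two coordinates, and identify $p_i$ with~$i$.

\begin{notation}
For $0\le k\le K$, a \emph{row of depth~$k$} is a residue class
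modulo~$2^k$. A row~$\alpha$ of depth $k<K$ has two \emph{children}
$\alpha_0,\alpha_1$, according to the value of~$b_k$. We put
\[
   h_\alpha:=\sum_{l<k}b_l\,\eta^l
   \qquad\text{and}\qquad
   m_\alpha:=h_\alpha+\tfrac12\eta^k,
\]
where $b_0,\dots,b_{k-1}$ are the digits shared by the members of~$\alpha$.

For a segment $e=[p_i,p_j]$, we write $e\subset\alpha$ if $i,j\in\alpha$. The
\emph{root} of~$e$ is the deepest such row, and the \emph{depth} of~$e$ is the
depth of its root, which is less than~$K$. The segment \emph{covers} the
half-integers between $i$ and~$j$.
\end{notation}

The following facts are immediate from the definition of the~$p_i$.

\begin{observation}\label{obs:rows}\
\begin{enumerate}
\item[(a)] The points of a row $\alpha$ of depth~$k$ satisfy
  $h_\alpha\le y<h_\alpha+2\eta^k$.
\item[(b)] The line $y=m_\alpha$ strictly separates $\alpha_0$ (below) from
  $\alpha_1$ (above).
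\item[(c)] Of two distinct rows of depth~$k$, one lies above the other by more
  than $\frac12\eta^{k-1}$.
\end{enumerate}
\end{observation}

\begin{definition}
Let $A$ and $B$ be disjoint subsets of $\{p_0,\dots,p_{n-1}\}$. A \emph{cell}
is a pair $(e,f)$ of a segment~$e$ with endpoints in~$A$ and a segment~$f$
with endpoints in~$B$. It stands for the tetrahedron
$\conv\big(e\times\{0\}\cup f\times\{1\}\big)$. Two cells $(e,f)$ and
$(e',f')$ \emph{collide} if
\begin{equation}\label{eq:collide}
   (1-s)\,a+s\,b\ =\ (1-s)\,a'+s\,b'
\end{equation}
for some $s\in(0,1)$ and some points $a,b,a',b'$ in the relative interiors of
$e,f,e',f'$, respectively.
\end{definition}

The section of the tetrahedron $(e,f)$ at height~$s$ is the parallelogram
$(1-s)e+sf$. Hence two cells collide exactly if their interiors meet.

\begin{proposition}\label{prop:cells}
Let $g$ be odd, and suppose that each of $A$ and~$B$ lies in a single residue
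class modulo~$g$. If no two members of a set~$\cC$ of cells collide, then
\[
   |\cC|\ \le\ 12\,K(K+1)\,\frac ng.
\]
\end{proposition}

We prove this in the next two steps. Call $e$ a \emph{lower edge} and $f$ an
\emph{upper edge} if $(e,f)\in\cC$. An upper edge~$f$ \emph{touches} a
row~$\alpha$ if there is a cell $(e,f)\in\cC$ such that $e$ has an endpoint
in~$\alpha$. The substitution $s\mapsto1-s$ exchanges the roles of $A$
and~$B$, so each definition and statement about upper edges has a counterpart
for lower edges.

\subsection{Step I: Excluding pairs of cells}\label{subsec:step1}

If $e$ has root~$\alpha$, let $\xi(e)$ be the $x$-coordinate of the point
where $e$ crosses the line $y=m_\alpha$.

\begin{lemma}\label{lem:exclude}\
\begin{enumerate}
\item[(a)] No two upper edges cross.
\item[(b)] If $(e,f),(e',f)\in\cC$, and $e,e'$ have the same root, whose depth
  is less than that of~$f$, then $e=e'$.
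\item[(c)] Let $(e,f),(e',f')\in\cC$, where $e,e'$ have the same root, and so
  do $f,f'$. If $\xi(e)<\xi(e')$, then $\xi(f)\le\xi(f')$.
\item[(d)] Let $\alpha,\alpha',\beta$ be rows of depth~$k$, with $\alpha$
  above~$\alpha'$. Let $f\subset\beta_0$ and $f'\subset\beta_1$ be upper edges
  such that $f$ touches~$\alpha$ and $f'$ touches~$\alpha'$. Then $f$ and~$f'$
  cover no common half-integer.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we assume the contrary and find a collision between distinct
cells.

(a) Let $(e,f),(e',f')\in\cC$, where $f$ crosses~$f'$, and pick
$a\in\relint e$ and $a'\in\relint e'$. For $s$ close to~$1$, the segments
$(1-s)a+sf$ and $(1-s)a'+sf'$ still cross. This gives~\eqref{eq:collide}.

(b) Let the common root $\alpha$ have depth~$k$, and let $\kappa$ be the slope
of~$f$. Since $f$ lies in a row of depth $k+1$, we have
$|\kappa|\le2\eta^{k+1}$. Hence $|\kappa x|\le\eta^k/10$ for $0\le x\le n$. By
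Observation~\ref{obs:rows}(a), the function $y-\kappa x$ is then less
than~$m_\alpha$ on~$\alpha_0$ and greater than~$m_\alpha$ on~$\alpha_1$. So it
takes the value~$m_\alpha$ at points $a\in\relint e$ and $a'\in\relint e'$.
The vector $a-a'$ is a multiple of the direction of~$f$. For $s$ close to~$1$,
the segments $(1-s)a+sf$ and $(1-s)a'+sf$ are therefore collinear and overlap.

(c) Let $\alpha$ and $\beta$ be the two roots. Write $e=[u_0,u_1]$ and
$f=[v_0,v_1]$ with $u_i\in\alpha_i$ and $v_i\in\beta_i$. For $s\in[0,1]$, the
segment from $(1-s)u_0+sv_0$ to $(1-s)u_1+sv_1$ crosses the line
\[
   y=(1-s)\,m_\alpha+s\,m_\beta
\]
in a single point, by Observation~\ref{obs:rows}(b). This point has the form
$(1-s)a+sb$ with $a\in\relint e$ and $b\in\relint f$. Its $x$-coordinate
varies continuously from $\xi(e)$ to~$\xi(f)$. The same construction for
$(e',f')$ gives a point on the same line whose $x$-coordinate varies from
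$\xi(e')$ to~$\xi(f')$. If $\xi(e)<\xi(e')$ and $\xi(f)>\xi(f')$, then the two
points coincide for some $s\in(0,1)$.

(d) Suppose that both edges cover the half-integer~$t$. Choose cells
$(e,f),(e',f')\in\cC$ such that $e$ has an endpoint in~$\alpha$ and $e'$ has
one in~$\alpha'$. By Observation~\ref{obs:rows}(c), there are points
$a\in\relint e$ and $a'\in\relint e'$ near these endpoints with
$y(a)-y(a')>\frac12\eta^{k-1}$.

Put $s_0=1-1/(2n)$. For $s_0\le s\le1$, the $x$-coordinates of the endpoints
of $(1-s)a+sf$ differ from those of~$f$ by less than~$\frac12$. So the
relative interior of this segment meets the line $x=t$, in a point whose
$y$-coordinate $\varphi(s)$ depends continuously on~$s$. Define $\varphi'(s)$
in the same way from $a'$ and~$f'$.

Since $\beta_0$ lies below~$\beta_1$, we have $\varphi(1)<\varphi'(1)$. On the
other hand, $f$ and~$f'$ both lie in~$\beta$, so
Observation~\ref{obs:rows}(a) gives
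\[
   \varphi(s_0)-\varphi'(s_0)\ >\ \frac{\eta^{k-1}}{4n}-2\eta^k
   \ =\ \eta^{k-1}\Big(\frac1{4n}-\frac1{10n}\Big)\ >\ 0.
\]
Hence $\varphi(s)=\varphi'(s)$ for some $s\in(s_0,1)$, which is a collision.
\end{proof}

\subsection{Step II: Counting the cells}\label{subsec:step2}

For rows $\alpha,\beta$ of any depths, let $\cF(\alpha,\beta)$ be the set of
upper edges $f\subset\beta$ that touch~$\alpha$. Call $(\alpha,\beta)$
\emph{active at} the half-integer~$t$ if some member of $\cF(\alpha,\beta)$
covers~$t$.

There are $4^k$ pairs of rows of depth~$k$. The heart of the proof is that
only about $2^k$ of them can be active at the same place.

\begin{lemma}\label{lem:active}
For each half-integer~$t$ and each $k<K$, at most $(k+1)\,2^k$ pairs of rows
of depth~$k$ are active at~$t$.
\end{lemma}

\begin{proof}
Let $R_k$ be the number in question, so that $R_0\le1$. Let $R'_k$ be the
number of pairs active at~$t$ whose first row has depth~$k$ and whose second
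row has depth~$k+1$. An active pair stays active if either row is replaced by
its parent.

Fix a row $\beta$ of depth~$k$. We claim that at most one row~$\alpha$ of
depth~$k$ makes both $(\alpha,\beta_0)$ and $(\alpha,\beta_1)$ active at~$t$.
If there were two, say $\alpha$ above~$\alpha'$, then the active pairs
$(\alpha,\beta_0)$ and $(\alpha',\beta_1)$ would contradict
Lemma~\ref{lem:exclude}(d). Summing over~$\beta$ gives $R'_k\le R_k+2^k$.

Passing to the children of the first row at most doubles the count. Hence
\[
   R_{k+1}\ \le\ 2R'_k\ \le\ 2R_k+2^{k+1},
\]
and the lemma follows by induction.
\end{proof}

Let $D_B$ be the number of pairs $(f,\alpha)$, where $f$ is an upper edge and
$\alpha$ is a row of the same depth as~$f$ that is touched by~$f$. Define
$D_A$ in the same way for lower edges.

\begin{lemma}\label{lem:D}
Both $D_A$ and $D_B$ are at most $3K(K+1)\,n/g$.
\end{lemma}

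\begin{proof}
Fix rows $\alpha,\beta$ of depth~$k$, and let $w(\alpha,\beta)$ be the number
of half-integers at which this pair is active. Let $v$ be the number of points
that are endpoints of members of $\cF(\alpha,\beta)$. By
Lemma~\ref{lem:exclude}(a) these segments form a plane graph, so
$|\cF(\alpha,\beta)|\le3v$.

The $v$ endpoints lie in $B\cap\beta$. Since $g$ is odd, their $x$-coordinates
are congruent modulo $2^kg$. For each endpoint, an incident edge therefore
covers the $2^kg$ half-integers immediately to its left, or those immediately
to its right. Each half-integer arises in this way from at most two endpoints.
Thus $2^kg\,v\le2w(\alpha,\beta)$, and
\[
   |\cF(\alpha,\beta)|\ \le\ \frac{6\,w(\alpha,\beta)}{2^kg}.
\]

Fewer than $n$ half-integers are covered at all. By Lemma~\ref{lem:active},
the sum of $w(\alpha,\beta)$ over all pairs of depth~$k$ is at most
$n(k+1)2^k$. Each pair $(f,\alpha)$ counted by~$D_B$ satisfies
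$f\in\cF(\alpha,\beta)$, where $\beta$ is the root of~$f$. Therefore
\[
   D_B\ \le\ \sum_{k=0}^{K-1}\frac{6n(k+1)}{g}\ =\ \frac{3K(K+1)\,n}{g}.
\]
The bound for $D_A$ follows by symmetry.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cells}]
We sort the cells $(e,f)\in\cC$ by comparing the depths of $e$ and~$f$.

\smallskip
\noindent\emph{The depth of $e$ is less than that of~$f$.} Fix $f$, let $k$ be
its depth, and suppose that it touches $r$~rows of depth~$k$. The rows of
depth at most~$k$ form a binary tree. In this tree, exactly $r-1$ rows have
one of these $r$~rows inside each of their two children. The root of~$e$ is
one of them, and by Lemma~\ref{lem:exclude}(b) it determines~$e$. Summing
over~$f$, we find at most $D_B$ cells of this kind.

\smallskip
\noindent\emph{The depth of $f$ is less than that of~$e$.} By symmetry, there
are at most $D_A$ such cells.

\smallskip
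\noindent\emph{The depths are equal.} Fix the roots $\alpha$ of~$e$ and
$\beta$ of~$f$. Suppose that the cells with these roots involve $r_A$ lower
and $r_B$ upper edges. By Lemma~\ref{lem:exclude}(a) and its counterpart,
$\xi$ is injective on these lower edges and on these upper edges. By
Lemma~\ref{lem:exclude}(c), the pairs $(\xi(e),\xi(f))$ form a chain in the
coordinatewise order. Each step along the chain introduces a new lower or a
new upper edge, so there are at most $r_A+r_B$ cells.

The $r_B$ upper edges give pairs $(f,\alpha)$ counted by~$D_B$, and each such
pair determines $\alpha$ and~$\beta$. The same holds for the lower edges
and~$D_A$. Summing over $(\alpha,\beta)$, we find at most $D_A+D_B$ cells of
this kind.

\smallskip
In total $|\cC|\le2(D_A+D_B)$, and Lemma~\ref{lem:D} finishes the proof.
\end{proof}

\subsection{Step III: The third coordinate}\label{subsec:step3}

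Write $i$ with $J$~ternary digits, least significant first, and replace the
digits $0,1,2$ by the words $00,10,11$. This gives a binary word
$c_0(i)\cdots c_{2J-1}(i)$ that determines~$i$. For $\zeta>0$, put
\[
   z_i:=\sum_{l=0}^{2J-1}c_l(i)\,\zeta^l,
   \qquad
   Z_n:=\big\{(p_i,z_i):0\le i<n\big\}\subset\R^3.
\]
For small~$\zeta$, the pencil of horizontal planes meets these points in the
lexicographic order of their words.

A \emph{layer of depth~$l$} is the set of all~$i$ whose words begin with a
given word of length~$l$. A layer~$V$ of depth $l<2J$ is the union of its
parts $A_V$ and~$B_V$, on which $c_l=0$ and $c_l=1$, respectively. We say that
$V$ \emph{splits} if both parts are nonempty.

\begin{observation}\label{obs:layers}
Let $l\in\{2j,2j+1\}$. Every layer of depth~$l$ lies in a single residue class
modulo~$3^j$, and each such class contains at most one layer of depth~$l$ that
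splits. Indeed, the layers of depth~$2j$ are these classes, and a layer of
depth $2j+1$ can split only if $c_{2j}=1$ on it.
\end{observation}

Any four indices \emph{belong to} the deepest layer~$V$ that contains them
all. They then meet both $A_V$ and~$B_V$. Their \emph{model} is the convex
hull of the corresponding points of $A_V\times\{0\}\cup B_V\times\{1\}$. Every
model is a three-dimensional simplex, because no three of the~$p_i$ are
collinear and no two of their segments are parallel.

\begin{lemma}\label{lem:models}
If $\zeta>0$ is sufficiently small, then $Z_n$ is in general position.
Moreover, if two tetrahedra on~$Z_n$ belong to the same layer and have
disjoint interiors, then their models have disjoint interiors.
\end{lemma}

\begin{proof}
Let $V$ be a layer of depth~$l$. Subtract from the third coordinate the
sum of the first $l$~terms of~$z_i$, which is constant on~$V$, and then divide
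by~$\zeta^l$. This invertible affine map takes the points of~$V$ to a
configuration that tends to $A_V\times\{0\}\cup B_V\times\{1\}$ as
$\zeta\to0$. Affine independence of four points is an open condition, and so
is the existence of a common interior point of two tetrahedra. Only finitely
many quadruples and pairs of quadruples occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Fix $\zeta$ as in Lemma~\ref{lem:models}, and consider a packing on~$Z_n$.
Let $V$ be a layer of depth $2j$ or $2j+1$ that splits. The members of the
packing that belong to~$V$ have models with pairwise disjoint interiors.

Consider first the models with three vertices in~$A_V$. Their base triangles
have pairwise disjoint interiors, since otherwise two models would overlap
just above the plane of their bases. The angles of these triangles add up to
at most a full turn at each point of~$A_V$, so there are at most $2|A_V|$ of
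them. Likewise, at most $2|B_V|$ models have three vertices in~$B_V$. The
layers of any one depth are disjoint, and there are $2J$ depths. So all layers
together contribute at most $4nJ$ tetrahedra of these two types.

The remaining models are cells for the pair $(A_V,B_V)$, and no two of them
collide. By Proposition~\ref{prop:cells} with $g=3^j$, there are at most
$12K(K+1)\,n/3^j$ of them. By Observation~\ref{obs:layers}, at most
$2\cdot3^j$ layers of depth $2j$ or $2j+1$ split. Summing over
$j=0,\dots,J-1$ gives at most $24\,nJK(K+1)$ tetrahedra of this type.

This establishes Theorem~\ref{thm:three}, and with it the Main Theorem.
\end{proof}

\end{document}
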